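\documentclass[11pt]{article}
\usepackage{natbib}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\calL{\mathcal{L}}
\def\calT{\mathcal{T}}
\def\cube{\{\pm1\}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}

\title{\textbf{Polynomial-time agnostic learning of halfspaces with queries under high-temperature Ising models}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
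Most guarantees for classification with arbitrary label noise assume independent covariates. When $n$ binary covariates instead follow a high-temperature Ising model, the fastest known method for coming within $\eps$ of the best halfspace takes time $n^{\widetilde O(1/\eps^2)}$. We show that membership queries reduce the time to $\poly(n,1/\eps)$. The result holds on every interaction graph, provided that the external fields are bounded and the total interaction at each site is below an absolute constant. For all sub-Gaussian Ising models of bounded width, which include those satisfying Dobrushin's condition, we obtain time $n^{O(\log(1/\eps))}$. The method has two parts. The first is a polynomial-time list decoder that locates each large Fourier coefficient up to a logarithmic distance, at any fixed temperature. The second turns the remaining uncertainty into a rank-one tensor in the independent coins of an exact sampler. At high temperature the same method learns decision trees agnostically, and intersections of polynomially many halfspaces from noiseless labels, in polynomial time.
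\end{abstract}

\section{Introduction}
A halfspace, or linear classifier, is a function $\sign(a\cdot x-a_0)$. Real labels are seldom generated by such a function, so it is natural to assume nothing about them and to ask for a rule whose error is at most $\opt+\eps$, where $\opt$ is the error of the best halfspace. This is the problem of \textit{agnostic learning}. It is easy statistically, since $O(n/\eps^2)$ examples suffice in dimension $n$. The difficulty is computational. For uniform covariates on $\cube^n$, polynomial regression takes time $n^{O(1/\eps^2)}$, and a $\poly(n,1/\eps)$ algorithm based on random examples would learn parities with noise \citep{kkms}.

This obstacle disappears if the learner may request labels at points of its choice. Such \textit{membership queries} are available, for instance, when the labels come from an experiment or from a model that is to be distilled. The classical query algorithms, however, redraw one block of covariates independently of the others, and their analysis rests on an orthonormal product basis. Both features are lost when the covariates are dependent, as genetic markers and pixels are. The standard model for such dependence is the Ising model. We ask whether halfspaces can be learned agnostically under this model in time polynomial in both $n$ and $1/\eps$.

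\subsection{Main results}
\label{sec1-1}
Let the covariate vector $X\in\cube^n$ have distribution
\begin{align}
\label{ising}
\mu(x)\propto\exp\Big(\sum_{i<j}J_{ij}x_ix_j+\sum_i b_ix_i\Big),
\end{align}
where $J$ is symmetric with zero diagonal. The \textit{width} of the model is $\max_i\sum_j|J_{ij}|$. We assume that the fields $b_i$ are bounded and put no restriction on the degrees or the geometry of the interaction graph. Theorem \ref{thm-half} gives a query algorithm with error $\opt+\eps$ whose running time is
\begin{itemize}
\item $\poly(n,1/\eps)$ if the width is at most $10^{-3}$;
\item $n^{O(\log(1/\eps))}$ if the width is bounded and $X$ is sub-Gaussian, as it is for every fixed width below $1$.
\end{itemize}
For high-temperature Ising models, the best earlier bound that we know of, with or without queries, is $n^{\widetilde O(1/\eps^2)}$ \citep{cgmv}.

Two ingredients may be of separate interest. The first is a Goldreich--Levin theorem for real frequencies (Theorem \ref{thm-list}). If a bounded function has correlation $\gamma$ with $\exp(\ii w\cdot x)$ under $\mu$, then in time $\poly(n,1/\gamma)$ we produce a list that contains a vector $v$ with $\sum_i\sin^2(v_i-w_i)=O(\log(1/\gamma))$. This holds at any bounded width. The second is a transfer from dependent to independent coordinates (Lemma \ref{lem-rank1}). It shows that correlation with a low frequency under $\mu$ implies correlation with a rank-one tensor under a product measure, at a polynomial loss.

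\subsection{Related literature}
\paragraph{Learning with queries.}
The algorithms of \citet{gl} and \citet{km} find the large Fourier coefficients of a function under the uniform distribution. They underlie the learning of DNF formulas \citep{jackson} and the agnostic learning of decision trees \citep{gkk}. \citet{feldman} shows that queries do not help distribution-free agnostic learning, so some assumption on the covariates is needed. For halfspaces under the Gaussian distribution, \citet{dkktz} obtain time $\poly(n)2^{\poly(1/\eps)}$. They give evidence that no proper learner runs in polynomial time and leave the improper case open. Our learner is improper.

\paragraph{Learning under graphical models.}
\citet{kanade} ask whether results for the uniform distribution carry over to rapidly mixing Markov random fields. The closest work to ours is \citet{cgmv}. For Ising models of bounded width with a Poincar\'e inequality under all pinnings, they learn halfspaces agnostically in time $n^{\widetilde O(1/\eps^2)}$, and intersections of $k$ halfspaces in time $n^{\widetilde O(\log (k+1)/\eps^2)}$. Their algorithm has the advantage of using only random examples. \citet{heidari} extend the Kushilevitz--Mansour algorithm to Bayesian networks and learn DNF formulas and decision trees for certain classes of networks. The idea of moving a learning problem to the input of an invertible sampler goes back to \citet{fjs}. It is developed for graphical models in the first version of \citet{cgmv} and in \citet{fyyz}. These works use the sampler to prove low-degree approximations, whose dimension is superpolynomial at small $\eps$. We use it to expose a rank-one structure.

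\paragraph{Tensor methods.}
Our Lemma \ref{lem-tt} is a sampled form of the tensor-train SVD \citep{oseledets}. It follows the improper learner for matrix product states of \citet{bakshi}, with quantum measurements replaced by the paired queries of \citet{km}. \citet{bakshi} also build covers of good product states one site at a time, in time $n^{\poly(1/\eps)}$. Our list decoder uses the same scheme with a coarser cover, which we can maintain in polynomial time. It extracts directions from a tensor by random Gaussian contractions, a device from \citet{bks} and \citet{mss}.

\subsection{Organization and notation}
Section \ref{sec2} describes the query model and two product structures inside the Ising model. Section \ref{sec3} explains and states the algorithm, and Section \ref{sec4} gives its guarantees. Section \ref{sec5} treats other classifiers and unknown parameters. Section \ref{sec6} discusses what remains open. The proofs for Section \ref{sec4} are in the appendix.

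We assume $n\geq2$ and set $\sign(0)=1$. Write $[k]=\{1,\dots,k\}$ and $x^I=\prod_{i\in I}x_i$. The Euclidean norm is $|\cdot|$, the Frobenius norm of a tensor is $\|\cdot\|_F$, and the $L^2$ norm under the distribution at hand is $\|\cdot\|$. For $v,w\in\R^k$, let
\[
e_w(x)=\exp\Big(\ii\sum_{i\leq k}w_ix_i\Big),\qquad D(v,w)=\sum_{i\leq k}\sin^2(v_i-w_i).
\]
The function $\sqrt D$ satisfies the triangle inequality, and adding $\pi$ to a coordinate of $w$ only changes the sign of $e_w$. The first $k$ coordinates of $w$ are denoted by $w_{\leq k}$. For a function $F$ on a uniform cube, $\widehat F(I)=\E[F(x)x^I]$. The letter $C$ and the notation $O(\cdot)$ and $\poly(\cdot)$ stand for constants that depend only on $\beta$, $B$ and $K$ in Conditions \ref{cond1} and \ref{cond3}.

\section{Set-up and Sampling Model}
\label{sec2}

\subsection{Queries and classifiers}
The learner knows $(J,b)$ and can draw unlabeled points from $\mu$. A query at $x$ returns an independent label $Y\in\{\pm1\}$ whose distribution is an arbitrary function of $x$. Deterministic labels are a special case. We allow functions of $x$ to use an independent random seed, and expectations include the seed. For $c$ with values in $[-1,1]$, put $\err(c)=(1-\E[Yc(X)])/2$. This is the misclassification probability when $c$ takes values $\pm1$.

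Arithmetic operations and draws from standard univariate distributions have unit cost. Running times are in expectation and cover both training and prediction at a random test point. A \textit{noisy oracle} for a function $F$ returns, on input $x$, an independent complex random variable with mean $F(x)$ and modulus at most $1$.

A function of $(x_1,\dots,x_m)$ is a \textit{tensor train} if it is given as a product of matrices $G_1(x_1)\cdots G_m(x_m)$, of which the first is a row and the last is a column. It has \textit{rank one} if it is a product of scalar functions $\varphi_i(x_i)$.

\subsection{Two product structures}
\label{sec2-2}
\paragraph{Free sets.}
The first structure is the coupling of \citet{es}. Draw $X\sim\mu$. Given $X$, independently mark each pair $\{i,j\}$ with probability $1-\exp(-|J_{ij}|-J_{ij}X_iX_j)$, and each site $i$ with probability $1-\exp(-|b_i|-b_iX_i)$. The \textit{free set} $S$ consists of the unmarked sites that lie in no marked pair. Given the other coordinates, those in $S$ are uniform (Lemma \ref{lem-free}). For $A\subseteq S$, we write $\E_A$ for the uniform average over the coordinates in $A$, with the others fixed at their values in $X$.

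\paragraph{Coins.}
The second structure is an exact sampler. Write $\mu(x)\propto\prod_i\pi_i(x_i)\prod_{i<j}\omega_{ij}(x_i,x_j)$, where $\pi_i(x_i)\propto e^{b_ix_i}$ is a probability distribution and
\[
\omega_{ij}(x_i,x_j)=\exp(J_{ij}x_ix_j-|J_{ij}|)\in[1-\rho_{ij},1],\qquad \rho_{ij}=1-e^{-2|J_{ij}|}.
\]
An \textit{update} of site $i$ draws a proposal $y\sim\pi_i$ and independent uniform variables $U_j\in[0,1]$, $j\neq i$. It sets $x_i=y$ if $U_j\leq\omega_{ij}(y,x_j)$ for all $j\neq i$, and leaves $x_i$ unchanged otherwise. Sweeps through the sites $1,\dots,n$ are run from the infinite past up to a last sweep, and $X$ is the final state.

We say that an update of $i$ \textit{consults} $j$ if $U_j>1-\rho_{ij}$. An update that consults no site accepts its proposal and has no children. Otherwise its \textit{children} are the latest earlier updates of $i$ and of each consulted site. The updates of the last sweep and all their descendants are \textit{active}. Let $N_i$ be the number of active updates of site $i$, and let $\xi_{i,1},\dots,\xi_{i,N_i}$ be their proposals, most recent first. For $s>N_i$, let $\xi_{i,s}$ be a fresh draw from $\pi_i$. We call the $\xi_{i,s}$ the \textit{coins}. We write $\xi^{(d)}=(\xi_{i,s})_{i\leq n,s\leq d}$, and $U$ for the collection of all the uniform variables.

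Edge filters and backward exploration are standard in exact and local sampling \citep{galves,fsy,lwy}. Listing each site's draws in order of use resembles the resampling table of \citet{mt}. What matters here is that the fields enter only through the coins.

\section{Method}
\label{sec3}

\subsection{Rationale from Fourier expansion}
\label{sec3-1}
For a function $c$ on $\cube^n$, define
\[
\|c\|_*=\inf\Big\{\sum_j|c_j|:\ c=\sum_jc_je_{w_j},\ c_j\in\C,\ w_j\in\R^n\Big\},
\]
where the sums are finite. Because real frequencies are allowed, every halfspace has $\|c\|_*=O(n\log n)$. By boosting, it is then enough to solve the following problem. A residual $r$ is given by a noisy oracle, and $|\E_\mu[re_w]|\geq\gamma$ for an unknown $w$. We must find some function that is correlated with $r$.

If $\mu$ were a product measure, we could use that $e_w$ has rank one. Discarding the small singular values of each unfolding of $r$ would give a tensor train that keeps the correlation with $e_w$. Under an Ising model this argument is not available, since the density of $\mu$ with respect to a product measure can have exponentially large norm.

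We proceed in two stages. We first find $v$ with $D(v,w)=O(\log(1/\gamma))$, adding one coordinate at a time. Each new coordinate increases the distance by at most $1$. To bring the distance back down, we approximate $re_v$ by a tensor train on a free set. If $w-v$ is large, then the approximation has a high-degree part that is aligned with a tensor power of one vector. A random contraction of this part gives a descent direction with probability $\gamma^{O(1)}$.

It remains to deal with $u=w-v$. Expanding $e_u$ in monomials costs $n^{O(\log(1/\gamma))}$. To do better, note that multiplying $\mu$ by $e_u$ adds an imaginary external field. For the sampler, this only reweights the coins, and it does so by a product over the sites. That product has infinite norm, as there are infinitely many coins. But late coins are rarely used, and analytic continuation lets us damp them. We end with a rank-one function of polynomial norm under a product measure, to which the tensor-train argument applies.

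\subsection{Proposed algorithm}
\label{sec3-2}
Fix $\gamma\in(0,1/3]$, and let $\beta$ and $B$ bound the width and the fields. Set $L=\log(1/\gamma)$, $p=e^{-2(\beta+B)}$ and
\begin{align}
\label{param}
R_0=\frac{800L}{p},\quad \kappa=\frac{\gamma^2e^{-R_0}}{3},\quad Q=\Big\lceil\frac3\kappa\Big\rceil,\quad R_1=\frac{16}{p}\log Q,\quad R=\lceil4R_1\rceil+1 .
\end{align}
Then $L\leq R_0\leq R_1\leq R=O(L)$. We write $\textsc{Sketch}(F,\tau)$ for the tensor train supplied by Lemma \ref{lem-tt}. The constant $C_0$ is that of Lemma \ref{lem-rank1}, and $\ell$ is the least even integer with $2^{\ell}\geq\exp(6K^2R+L+1)$.

Algorithm \ref{alg-main} has two versions. At high temperature it uses Step 2a with $\alpha=e^{-C_0R}/2$. For sub-Gaussian models it uses Step 2b with $\alpha=\gamma/\{4e(\pi n)^\ell\}$.

\begin{algorithm}[H]
\textbf{Input}: $(J,b)$, the label oracle, and $\gamma$.

\textbf{Output}: a function $h$ with values in $[-1,1]$ and the classifier $\sign(h)$.

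Start from $h=0$ and run at most $2/\alpha^2+1$ rounds of the following steps.

\textbf{Step 1: Locate frequencies}. Let $r(x)=\E[(Y-h)/2\mid X=x]$, with noisy oracle $(Y-h)/2$. Compute a list $\calL$ by Algorithm \ref{alg-list}.

\textbf{Step 2a: Candidates from the coins}. Let $d=\lceil C_0R\rceil$, and treat the first $d$ coins of each site as one coordinate. For each $v\in\calL$, let $F_v(\xi^{(d)})=\E[r(X)e_v(X)\mid\xi^{(d)}]$ and $G=\textsc{Sketch}(F_v,\alpha/2)$. If $G\neq0$, form
\[
g(x)=\re\{e_v(x)\overline{G(\xi^{(d)})}\}/\|G\|,
\]
where $\xi^{(d)}$ is drawn with a new seed from its conditional law given $X=x$.

\textbf{Step 2b: Candidates from monomials}. For each $v\in\calL$ and $|I|<\ell$, form $\pm x^I\cos(v\cdot x)$ and $\pm x^I\sin(v\cdot x)$.

\textbf{Step 3: Update}. Pool the candidates from $\lceil C\log(2/\alpha)\rceil$ independent runs of Steps 1 and 2. Add $\pm\sign(h)$, which share the seed of $h$. Estimate $\E[(Y-h)g]$ to within $\alpha/4$ for each candidate $g$. If some estimate is at least $\alpha$, replace $h$ by $h+\alpha g/2$, clipped to $[-1,1]$. Otherwise stop.
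\caption{Agnostic learner}
\label{alg-main}
\end{algorithm}

Step 3 is a standard form of boosting. The test against $\sign(h)$ plays the role of calibration in \citet{ghkrw}.

The list decoder prunes its candidates with a score. For $v\in\R^k$, draw $(X,S)$, let $A^\circ$ contain each element of $S\cap[k]$ independently with probability $1/2$, and define
\[
m_k(v)=\E\big|\E_{A^\circ}[re_v]\big|^2 .
\]
Two oracle calls at independent points of the same subcube give an unbiased estimate of $m_k(v)$ of modulus at most $1$.

\begin{algorithm}[H]
\textbf{Input}: a noisy oracle for $r$. \quad \textbf{Output}: the list $\calL=\calL_n$.

Let $\calL_0$ contain the empty vector.

\For{$k=1,\dots,n$}{
Append a zero to each vector in $\calL_{k-1}$. From each of them, run $\lceil\gamma^{-C}\log(20n)\rceil$ independent chains of $s_0=\lceil(20000/p)\log(R/R_0)\rceil$ steps of Algorithm \ref{alg-step}.

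Estimate $m_k$ to within $\kappa$ at every vector visited, including the starting vectors. Keep those whose estimate is at least $2\kappa$.

Form $\calL_k$ by greedily selecting kept vectors at pairwise distance $D\geq R_1$, until none can be added or $Q$ have been selected.
}
\caption{List decoder}
\label{alg-list}
\end{algorithm}

\begin{algorithm}[H]
\textbf{Input}: $v\in\R^k$. \quad \textbf{Output}: $v'\in\R^k$, equal to $v$ except as stated in Step 3.

\textbf{Step 1}. Draw $(X,S)$ and let $A=S\cap[k]$. Regard $re_v$ as a function on the uniform cube $\cube^A$, and compute $G=\textsc{Sketch}(re_v,\gamma/4)$.

\textbf{Step 2}. Draw $t$ uniformly from $[2R]$. By a fair coin, let $(a_I)$ be the real part or the imaginary part of $(\widehat G(I))$. Let $T$ be the symmetric tensor of order $t$ with $T(y,\dots,y)=\sum_{|I|=t}a_Iy^I$. Draw independent standard Gaussian vectors $z_1,\dots,z_{t-1}$. Let $\zeta\in\R^A$ be $T(z_1,\dots,z_{t-1},\cdot)$, scaled to unit length and given a random sign. If $A$ is empty or this vector is zero, return $v$.

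\textbf{Step 3}. Let $\eta=1/500$ and $H=\{i\in A:|\zeta_i|>\eta/\sqrt t\}$. With probability $1/2$, draw $v'_i$ independently and uniformly from $[0,\pi)$ for $i\in H$. Otherwise set $v_i'=v_i+\sqrt t\,\zeta_i/50$ for $i\in A\setminus H$.
\caption{Descent step}
\label{alg-step}
\end{algorithm}

The tensor $T$ can have $n^{2R}$ entries and is never written down. Its contraction is computed directly from the tensor train $G$.

\section{Theoretical Properties}
\label{sec4}
We use the following assumptions on the covariates.

\begin{condition}[Bounded width and fields]
\label{cond1}
There are constants $\beta$ and $B$ such that $\sum_j|J_{ij}|\leq\beta$ and $|b_i|\leq B$ for all $i$.
\end{condition}

\begin{condition}[High temperature]
\label{cond2}
$\sum_j|J_{ij}|\leq10^{-3}$ for all $i$.
\end{condition}

\begin{condition}[Sub-Gaussian covariates]
\label{cond3}
There is a constant $K$ such that $\E\exp\{a\cdot(X-\E X)\}\leq\exp(K^2|a|^2/2)$ for all $a\in\R^n$.
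\end{condition}

Condition \ref{cond1} allows low temperatures. Condition \ref{cond2} is within a constant factor of the phase transition of the Curie--Weiss model, which occurs at width $1$. If $\beta<1$, then Dobrushin's condition holds, and Condition \ref{cond3} follows with $K$ depending only on $\beta$ \citep{kulske}. In particular, Condition \ref{cond2} implies Condition \ref{cond3}.

\subsection{Locating the large frequencies}
We begin with the tensor-train approximation under a product measure.

\begin{lemma}[Tensor-train sketch]
\label{lem-tt}
Let $F$ have a noisy oracle on a product of $m$ sets of size at most $q$, equipped with a known product distribution of full support. For $\tau\in(0,1)$, one can compute in time $\poly(m,q,1/\tau)$ a tensor train $G$ and its norm such that, with probability at least $0.9$,
\[
|\E[(F-G)\varphi]|\leq\tau\|\varphi\|\ \text{ for every rank-one }\varphi,\qquad |\E[(F-G)\overline G]|\leq\tau\|G\|,\qquad \|G\|\leq2 .
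\]
\end{lemma}

The next lemma allows us to apply the sketch on a free set. It also shows that a free set retains a constant share of any distance.

\begin{lemma}[Free sets]
\label{lem-free}
Assume Condition \ref{cond1}. Given $S$ and $X_{S^c}$, the vector $X_S$ is uniform. Moreover, for all $a\in[0,1]^n$,
\[
\E\prod_{i\in S}(1-a_i)\leq\exp\Big(-\frac p2\sum_ia_i\Big).
\]
\end{lemma}

In the rest of this subsection, $r$ is any function on $\cube^n$ with a noisy oracle, and $w\in\R^n$ is a fixed vector with $|\E_\mu[re_w]|\geq\gamma$.

\begin{lemma}[Scores]
\label{lem-score}
Assume Condition \ref{cond1}. Then $m_k(v)\geq\gamma^2\exp\{-D(v,w_{\leq k})\}$ for all $v\in\R^k$. Any family of vectors with $m_k\geq\kappa$ and pairwise distances $D\geq R_1$ has fewer than $Q$ members.
\end{lemma}

\begin{lemma}[Descent]
\label{lem-step}
Assume Condition \ref{cond1}. Algorithm \ref{alg-step} takes time $\poly(n,1/\gamma)$. If $R_0\leq D(v,w_{\leq k})\leq R$, then with probability at least $e^{-CR}$,
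\[
D(v',w_{\leq k})\leq(1-p/20000)\,D(v,w_{\leq k}).
\]
\end{lemma}

A descent step succeeds only with inverse polynomial probability. This is affordable because $R/R_0$ is bounded, so only a bounded number of consecutive successes is needed between two prunings.

\begin{theorem}[List decoding of real frequencies]
\label{thm-list}
Assume Condition \ref{cond1}. Algorithm \ref{alg-list} takes time $\poly(n,1/\gamma)$ and returns at most $Q=\poly(1/\gamma)$ vectors. With probability at least $0.9$, one of them satisfies $D(v,w)\leq R=O(\log(1/\gamma))$.
\end{theorem}

The order of the radius cannot be improved for lists of size $\poly(1/\gamma)$. For $r=1$ and uniform $\mu$, every vector with $\lfloor2\log_2(1/\gamma)\rfloor$ coordinates equal to $\pi/4$ and the others zero has correlation at least $\gamma$. As $n$ grows, arbitrarily many such vectors have disjoint supports.

\subsection{Upper bounds for the classification error}
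We turn to the second stage, starting with the properties of the sampler.

\begin{lemma}[Coins]
\label{lem-coins}
Assume Conditions \ref{cond1} and \ref{cond2}.
\begin{itemize}
\item[\textup{(a)}] The $N_i$ are functions of $U$, and $\E\prod_{i\in I}2^{N_i}\leq e^{25|I|}$ for every $I\subseteq[n]$.
\item[\textup{(b)}] The coins $\xi_{i,s}\sim\pi_i$ are independent of each other and of $U$. The output $X$ has law $\mu$ and is a function of $U$ and $(\xi_{i,s})_{s\leq N_i}$. If the coins are instead drawn from positive distributions $\pi_i'$, the same function has law proportional to $\mu\prod_i(\pi_i'/\pi_i)$.
\item[\textup{(c)}] One can draw $X$ given $\xi^{(d)}$, and $\xi^{(d)}$ given $X$, in expected time $\poly(n,d)$, where the expectation includes the conditioning variable.
\end{itemize}
\end{lemma}

\begin{lemma}[Transfer to a rank-one tensor]
\label{lem-rank1}
Assume Conditions \ref{cond1} and \ref{cond2}. There is an absolute constant $C_0\geq1$ with the following property. Let $R\geq1$ and $d=\lceil C_0R\rceil$. Suppose that $F:\cube^n\to\C$ and $u\in\R^n$ satisfy
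\[
|F|\leq1,\qquad D(u,0)\leq R,\qquad|\E_\mu[Fe_u]|\geq e^{-R}.
\]
Then some nonzero $\varphi=\prod_i\varphi_i(\xi_{i,1},\dots,\xi_{i,d})$ satisfies $|\E[F(X)\varphi]|\geq e^{-C_0R}\|\varphi\|$.
\end{lemma}

Neither the loss $e^{-C_0R}$ nor the alphabet size $2^d$ depends on $n$. At the radius given by Theorem \ref{thm-list}, both are powers of $\gamma$. This leads to our general learning guarantee.

\begin{theorem}[Competing with functions of small Fourier norm]
\label{thm-main}
Assume Condition \ref{cond1}. Let $W\geq1$, $\eps\in(0,1)$ and $\gamma=\eps/(3W)$. Run Algorithm \ref{alg-main} with Step 2a under Condition \ref{cond2}, or with Step 2b under Condition \ref{cond3}. With probability at least $0.9$,
\begin{align}
\label{resid}
\sup_{w\in\R^n}|\E[(Y-h)e_w]|\leq2\gamma,
\end{align}
and $\err(\sign h)\leq\err(c)+\eps$ for every $c:\cube^n\to[-1,1]$ with $\|c\|_*\leq W$. The running time is $\poly(n,W,1/\eps)$ in the first case and $n^{O(\log(3W/\eps))}$ in the second.
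\end{theorem}

To apply this to halfspaces with arbitrary real weights, we bound their Fourier norm.

\begin{lemma}[Fourier norm of halfspaces]
\label{lem-half}
Every halfspace $c$ on $\cube^n$ has $\|c\|_*\leq Cn\log n$. Under Conditions \ref{cond1} and \ref{cond3}, for every $\eps\in(0,1/2)$ there is $c':\cube^n\to[-1,1]$ with $\E_\mu|c-c'|\leq C\eps$ and $\|c'\|_*\leq C\eps^{-3}$.
\end{lemma}

Since $|\err(c)-\err(c')|\leq\E_\mu|c-c'|/2$, the main result follows from Theorem \ref{thm-main} with $W=C\eps^{-3}$, after rescaling $\eps$.

\begin{theorem}[Agnostic learning of halfspaces]
\label{thm-half}
Assume Condition \ref{cond1} and let $\eps\in(0,1/2)$. For arbitrary labels, a classifier with error at most $\opt+\eps$ can be found by membership queries, with probability at least $0.9$, in time $\poly(n,1/\eps)$ under Condition \ref{cond2} and in time $n^{O(\log(1/\eps))}$ under Condition \ref{cond3}.
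\end{theorem}

Compared with $n^{\widetilde O(1/\eps^2)}$, the first bound removes $\eps$ from the exponent. The second makes the exponent logarithmic in $1/\eps$, and requires no mixing assumption beyond sub-Gaussian tails.

\section{Extensions}
\label{sec5}

\subsection{Extension to other classifiers}
Algorithm \ref{alg-main} depends on the class of classifiers only through $W$.

\begin{corollary}
\label{cor}
Under Conditions \ref{cond1} and \ref{cond2}, the following can be learned by membership queries with probability at least $0.9$.
\begin{itemize}
\item[\textup{(i)}] Decision trees with $k$ leaves, agnostically, in time $\poly(n,k,1/\eps)$.
\item[\textup{(ii)}] Boolean functions of $k$ halfspaces, agnostically, in time $\poly(n)(2k/\eps)^{O(k)}$.
\item[\textup{(iii)}] Functions $\sign(\sum_{j\geq1}a_jc_j-a_0)$, where the $c_j$ are halfspaces and the $a_j$ are integers with $\sum_{j\geq0}|a_j|\leq k$, to error $\eps$ from noiseless labels, in time $\poly(n,k,1/\eps)$. This covers intersections and majorities of polynomially many halfspaces.
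\end{itemize}
\end{corollary}

\begin{proof}
The norm $\|\cdot\|_*$ is submultiplicative, and $x_i=-\ii\exp(\ii\pi x_i/2)$. So the indicator of a subcube has norm at most $1$, and a tree has norm at most $k$. This gives (i). For (ii), approximate each halfspace to within $\eps/k$ by Lemma \ref{lem-half}, and substitute the approximations in the multilinear extension of the outer function. On $[-1,1]^k$, that extension and its partial derivatives are bounded by $1$, as are its coefficients. The result is within $\eps$ in $L^1(\mu)$ and has norm $(2k/\eps)^{O(k)}$.

For (iii), let $s=2(\sum_ja_jc_j-a_0)+1$. Then $Y=\sign(s)$, $|s|\geq1$ and $\|s\|_*\leq W=Ckn\log n$. Since $Y-h$ is zero or has the sign of $Y$, (\ref{resid}) gives $\P(\sign h\neq Y)\leq\E|Y-h|\leq\E[(Y-h)s]\leq2\gamma W\leq\eps$.
\end{proof}

\subsection{Extension to unknown parameters}
Under Conditions \ref{cond1} and \ref{cond2}, the learner need not know $(J,b)$. The parameters of an Ising model with bounded width and fields can be estimated to $\ell_1$-error $\delta$ from unlabeled samples in time $\poly(n,1/\delta)$ \citep{klivansmeka}. Dividing the estimate of $J$ by $1+10^3\delta$ restores Condition \ref{cond2}. The resulting model $\widehat\mu$ is within $O(n\delta)$ of $\mu$ in total variation, and it can be sampled by Lemma \ref{lem-coins}. We run the learner under $\widehat\mu$ with $\delta=\eps/n$. The error of every classifier changes by $O(\eps)$. So the first bound of Theorem \ref{thm-half} and Corollary \ref{cor} remain valid, up to the small probability that the estimation fails.

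\section{Discussion}
\label{sec6}
We have shown that, with queries, halfspaces can be learned agnostically in polynomial time under weakly dependent Ising models on arbitrary graphs. The result is theoretical. The degree of the polynomial in $1/\eps$ is a very large constant, and we have not tried to optimize it or the threshold $10^{-3}$. For widths between $10^{-3}$ and $1$ we prove only the bound $n^{O(\log(1/\eps))}$. The list decoder already runs in polynomial time in that range, so a sampler with the properties in Lemma \ref{lem-coins} would close the gap. It would also be of interest to allow unbounded fields and hard constraints, for which free sets can be very small.

\appendix
\section{Proofs for the list decoder}

\begin{proof}[Proof of Lemma \ref{lem-tt}]
Let $\delta=\tau^2/(12m^2)$, and let $H_k$ be the $L^2$ space of the $k$-th coordinate. We build spaces $V_k\subseteq V_{k-1}\otimes H_k$ of dimension at most $1/\delta$, starting from $V_0=\C$. Given an orthonormal basis $(u_a)$ of $V_{k-1}\otimes H_k$, put
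\[
M_{ab}=\E\big[F(x,y)\overline{u_a(x)}\ \overline{F(x',y)}u_b(x')\big].
\]
Here $x$ and $x'$ are independent copies of the first $k$ coordinates, and $y$ holds the others. The matrix $M$ is positive semidefinite, and its trace is at most $1$ by Bessel's inequality. Two oracle calls give an unbiased estimate of each entry with second moment at most $1$. By Chebyshev's inequality, polynomially many calls give a Hermitian $\widehat M$ within $\delta$ of $M$ in operator norm, except with probability $1/(20m)$.

Let $V_k$ be spanned by the eigenvectors of $\widehat M$ with eigenvalue at least $2\delta$. On the above event, Weyl's inequality gives $\dim V_k\leq1/\delta$. (If the dimension is larger, we stop and return $G=0$.) On the orthogonal complement $V_k'$ of $V_k$ in $V_{k-1}\otimes H_k$, the quadratic form of $M$ is at most $3\delta$.

Let $F_0$ be the projection of $F$ on $V_m$. For $k\geq1$, let $F_k$ be its projection on $V_k'\otimes H_{k+1}\otimes\dots\otimes H_m$. Then $F=F_0+F_1+\dots+F_m$. As a kernel in $(x,y)$, the function $F_k$ has operator norm at most $\sqrt{3\delta}=\tau/(2m)$. Hence $|\E[(F-F_0)\varphi]|\leq\tau\|\varphi\|/2$ for every rank-one $\varphi$.

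Finally, we estimate the coefficients of $F_0$ in the basis of $V_m$. This gives $G\in V_m$ with $\|G-F_0\|\leq\tau/2$, except with probability $1/20$. The bases are defined recursively, so $G$ is a tensor train. The first inequality follows, and the second holds because $F-F_0$ is orthogonal to $G$. The second implies $\|G\|\leq\|F\|+\tau\leq2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-free}]
In the joint probability of $X$ and the marks, an unmarked pair contributes the constant factor $e^{-|J_{ij}|}$, and an unmarked site contributes $e^{-|b_i|}$. So the joint probability does not depend on $X_S$, which proves the first claim.

Given $X$, each site is free with probability at least $p$. The variables $g_i=1-a_i\mathbf 1\{i\in S\}$ are functions of the independent marks, and each mark affects at most two of them. In this situation the generalized H\"older inequality of \citet{finner} states that $\E\prod_ig_i\leq\prod_i(\E g_i^2)^{1/2}$, where expectations are conditional on $X$. It remains to note that $\E g_i^2\leq\E g_i\leq1-pa_i$.
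\end{proof}

We record a consequence. Let $A=S\cap[k]$, $v\in\R^k$ and $u=(w-v)_A$. Then $\E_\mu[re_w]=\E\,\E_A[re_w]$. On the subcube, $e_w$ and $e_ve_u$ differ by a constant of modulus one. Therefore
\begin{align}
\label{local}
\E\big|\E_A[re_ve_u]\big|\geq\gamma .
\end{align}
On $\cube^A$, the Fourier coefficients of $e_u$ are $\ii^{|I|}c_I$, where
\begin{align}
\label{coef}
c_I=\prod_{i\in I}\sin u_i\prod_{i\in A\setminus I}\cos u_i .
\end{align}

\begin{proof}[Proof of Lemma \ref{lem-score}]
Let $F=re_v$ on $\cube^A$. By (\ref{coef}) and the Cauchy--Schwarz inequality,
\[
|\E_A[Fe_u]|^2\leq\Big(\sum_I2^{-|I|}|\widehat F(I)|^2\Big)\prod_{i\in A}(1+\sin^2u_i).
\]
The product is at most $\exp\{D(v,w_{\leq k})\}$. A set $I\subseteq A$ is disjoint from $A^\circ$ with probability $2^{-|I|}$, so the sum has expectation $m_k(v)$. The first claim now follows from (\ref{local}) and Jensen's inequality.

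Suppose that $v_1,\dots,v_Q$ violate the second claim. On $\cube^{A^\circ}$, the sum $\sum_j|\E_{A^\circ}[re_{v_j}]|^2$ is at most the operator norm of the Gram matrix of the $e_{v_j}$. That norm is at most $1+\sum_{j\neq l}\prod_{i\in A^\circ}|\cos(v_{j,i}-v_{l,i})|$. Use $|\cos|\leq1-\sin^2/2$, average over $A^\circ$ given $S$, and apply Lemma \ref{lem-free}. Each product has expectation at most $e^{-pR_1/8}=Q^{-2}$. Thus $3\leq Q\kappa\leq2$, a contradiction.
\end{proof}

The analysis of the descent step uses the following fact about random contractions.

\begin{lemma}
\label{lem-round}
Let $T\neq0$ be a real symmetric tensor of order $t\geq1$, and let $\theta$ be a unit vector with $|T(\theta,\dots,\theta)|\geq6^{-t}\|T\|_F$. For independent standard Gaussian vectors $z_j$, the vector $\zeta=T(z_1,\dots,z_{t-1},\cdot)$ satisfies $|\zeta\cdot\theta|>|\zeta|/12$ with probability at least $e^{-80t}$.
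\end{lemma}

\begin{proof}
Put $z_j'=z_j+\sqrt{72}\,\theta$ and $Z_j=\E\,T(z_1',\dots,z_j',z_{j+1},\dots,z_t)^2$. Then $Z_0=\|T\|_F^2$, and Jensen's inequality gives $Z_t\geq72^tT(\theta,\dots,\theta)^2\geq2^tZ_0$. For $0\leq j<t$, let
\[
\zeta'=T(z_1',\dots,z_j',\cdot,z_{j+2},\dots,z_t),\qquad V=\zeta'\cdot\theta .
\]
Then $\E|\zeta'|^2=Z_j$ and $Z_{j+1}=Z_j+72\,\E V^2$. Choose $j$ with $Z_{j+1}\geq2Z_j$, so that $\E V^2\geq\E|\zeta'|^2/72>0$. For the event $\mathcal E=\{V^2>|\zeta'|^2/144\}$ we get
\[
\tfrac12\E V^2\leq\E\big[V^2-|\zeta'|^2/144\big]\leq\E[V^2\mathbf 1_{\mathcal E}]\leq\{\E V^4\cdot\P(\mathcal E)\}^{1/2}.
\]
The variable $V$ is affine in each Gaussian vector separately. The bound $\E(a+b\cdot z)^4\leq3(a^2+|b|^2)^2$, Minkowski's inequality and induction give $\E V^4\leq3^t(\E V^2)^2$. So $\P(\mathcal E)\geq3^{-t}/4$.

By the symmetry of $T$, the vector $\zeta'$ is $\zeta$ with $j$ of its arguments shifted. The likelihood ratio of this shift has second moment $e^{72j}$. By the Cauchy--Schwarz inequality, the corresponding event for $\zeta$ has probability at least $\P(\mathcal E)^2e^{-72t}\geq e^{-80t}$.
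\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-step}]
\textit{Running time.} The coefficients $\widehat G(I)$ form a tensor train in the indicators $\mathbf 1\{i\in I\}$, with matrices $\{G_i(1)\pm G_i(-1)\}/2$. Up to a common factor, $\zeta_j$ is the real or imaginary part of
\[
\sum_{\sigma}\widehat G(\sigma([t]))\prod_{l<t}z_{l,\sigma(l)},
\]
where $\sigma$ runs over the injections $[t]\to A$ with $\sigma(t)=j$. We scan the coordinates in $A$ and keep one partial row vector for each subset of $[t]$ already assigned. This takes time $2^t\poly(n,1/\gamma)=\poly(n,1/\gamma)$.

\textit{A good subcube.} Write $D=D(v,w_{\leq k})$. Reduce $u=(w-v)_A$ modulo $\pi$ to $[-\pi/2,\pi/2]^A$, and put $\Delta=\sum_{i\in A}\sin^2u_i$. Since $e^{-a}\leq1-a/2$ on $[0,1]$, Lemma \ref{lem-free} gives $\E e^{-\Delta}\leq e^{-pD/4}$. Hence $\P(\Delta<pD/8)\leq e^{-pD/8}\leq\gamma/4$. By (\ref{local}), $|\E_A[re_ve_u]|\geq\gamma/2$ with probability at least $\gamma/2$. Together with Lemma \ref{lem-tt}, this shows that with probability at least $\gamma/5$,
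\[
100L\leq pD/8\leq\Delta\leq R,\qquad\|G\|\leq2,\qquad\Big|\sum_I\ii^{|I|}\widehat G(I)c_I\Big|\geq\gamma/4 .
\]
We condition on this event.

\textit{A good degree.} The weights $c_I^2$ form a distribution under which $|I|$ is a sum of independent indicators with mean $\Delta$. By Chernoff's bounds, the sets with $|I|\notin[\Delta/2,2\Delta]$ have total weight at most $2e^{-\Delta/8}$. They contribute at most $2\sqrt2e^{-\Delta/16}\leq\gamma/8$ to the sum above. So for some integer $t\in[\Delta/2,2\Delta]$ and one choice of real or imaginary part,
\[
\Big|\sum_{|I|=t}a_Ic_I\Big|\geq\frac{\gamma}{32\Delta}.
\]
The algorithm makes these choices with probability $1/(4R)$.

The sum is obtained from the multilinear polynomial $P(y)=T(y,\dots,y)$ as follows: for each $i$ in turn, replace $P=P_0+y_iP_1$ by $P_0\cos u_i+P_1\sin u_i$. If $|u_i|\leq\pi/4$, this operation is $\cos u_i$ times evaluation at $y_i=\tan u_i$. Otherwise we write it as a combination of the evaluations at $y_i=\pm1$. The coefficients are $(\cos u_i\pm\sin u_i)/2$, and their moduli sum to at most $1$. Hence $|P(y)|\geq\gamma/(32\Delta)$ for some $y$ with $y_i=\tan u_i$ when $|u_i|\leq\pi/4$ and $y_i=\pm1$ otherwise. In both cases,
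\begin{align}
\label{yprop}
\sin^2u_i\leq y_i^2\leq2\sin^2u_i,\qquad|y_i-\sin u_i\cos u_i|\leq3\sin^2u_i .
\end{align}
Let $\theta=y/|y|$. We have $\|T\|_F\leq2/\sqrt{t!}$ and $|y|^2\leq2\Delta\leq4t$. Also $\gamma/(64\Delta)\geq e^{-\Delta/4}\geq e^{-t/2}$, because $\Delta\geq100L$. Thus
\[
\frac{|T(\theta,\dots,\theta)|}{\|T\|_F}\geq\frac{\gamma}{64\Delta}\cdot\frac{\sqrt{t!}}{(4t)^{t/2}}\geq(2e)^{-t}\geq6^{-t}.
\]
By Lemma \ref{lem-round}, the unit vector $\zeta$ satisfies $\zeta\cdot y\geq|y|/12\geq\sqrt\Delta/12$ with probability at least $e^{-160R}/2$.

\textit{The move.} Suppose first that $\sum_{i\in H}\zeta_iy_i\geq\sqrt\Delta/24$. Then $\sum_{i\in H}\sin^2u_i\geq\Delta/1152$ by the Cauchy--Schwarz inequality and (\ref{yprop}). Also $|H|\leq t/\eta^2\leq2R/\eta^2$. With probability at least $(\eta^2/2)^{|H|}/2$, the algorithm redraws the coordinates in $H$ and obtains $|\sin(w_i-v_i')|\leq\eta^2$ for all of them. Their new contribution to the distance is at most $t\eta^2\leq\Delta/125000$. So the distance falls by at least $\Delta/2500$.

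Otherwise $\sum_{i\in A\setminus H}\zeta_iy_i\geq\sqrt\Delta/24$. Outside $H$ we have $|\zeta_i|\leq\eta\sqrt{2/\Delta}$, so (\ref{yprop}) gives
\[
\sum_{i\in A\setminus H}\zeta_i\sin u_i\cos u_i\geq\big(1/24-3\sqrt2\eta\big)\sqrt\Delta\geq\sqrt\Delta/32 .
\]
With probability $1/2$ the algorithm moves along $\zeta$ with step size $s=\sqrt t/50$. Since $\sin^2(a-\delta)\leq\sin^2a-2\delta\sin a\cos a+\delta^2$, the distance falls by at least $s(\sqrt\Delta/16-s)$. This is at least $\Delta/2500$ for $t\in[\Delta/2,2\Delta]$.

In both cases the decrease is at least $pD/20000$. The product of the probabilities used above is at least $e^{-CR}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-list}]
Every list has at most $Q$ members and $s_0=O(1)$, so the running time is polynomial. Suppose that $\calL_{k-1}$ contains a vector within distance $4R_1$ of $w_{\leq k-1}$, which is true for $k=1$. We show that the same holds at stage $k$, except with probability $1/(10n)$.

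After a zero is appended, the distance is at most $R$. By Lemma \ref{lem-step} and the choice of $s_0$, a chain started at this vector visits a vector within distance $R_0$ of $w_{\leq k}$ with probability at least $e^{-CRs_0}=\gamma^{O(1)}$. If the constant in Algorithm \ref{alg-list} is large enough, some chain visits such a vector $v$, except with probability $1/(20n)$. With polynomially many samples, all the scores are accurate to within $\kappa$, except with probability $1/(20n)$.

On these events, Lemma \ref{lem-score} gives $m_k(v)\geq3\kappa$, so $v$ is kept. Every kept vector has $m_k\geq\kappa$, so the greedy selection ends with fewer than $Q$ vectors. One of them is therefore within distance $R_1$ of $v$. Its distance from $w_{\leq k}$ is at most $(\sqrt{R_0}+\sqrt{R_1})^2\leq4R_1$.
\end{proof}

\section{Proofs for the learning guarantees}

\begin{proof}[Proof of Lemma \ref{lem-coins}]
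(a) Whether an update is active depends only on $U$. Let $\rho=1/500$, so that $\sum_j\rho_{ij}\leq\rho$. Define $\Gamma_{ij}=\rho_{ij}/\sqrt\rho$ for $i\neq j$ and $\Gamma_{ii}=\sqrt\rho$. The matrix $\Gamma$ is symmetric, and its row sums are at most $2\sqrt\rho$.

By a \textit{tree} we mean a finite rooted tree of distinct updates whose root is in the last sweep, and in which every other vertex is the latest update of its site before its parent. A tree is \textit{present} if every non-root vertex is a child of its parent in the sense of Section \ref{sec2-2}. This event depends only on the uniform variables at the vertices of the tree. So vertex-disjoint trees are present independently.

Consider a vertex at site $i$, and let $A$ be the set of sites other than $i$ among its children in the tree. If $A$ is nonempty, the vertex must consult all of $A$. This has probability $\prod_{j\in A}\rho_{ij}\leq\Gamma_{ii}\prod_{j\in A}\Gamma_{ij}$. If its only child is at site $i$, it must consult some site, which has probability at most $\rho\leq\Gamma_{ii}$. Since $\Gamma_{ii}\leq1$, the probability $P(\calT)$ that a tree $\calT$ is present is at most the product of $\Gamma$ over its edges.

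A tree is determined by its shape and the sites of its vertices. There are at most $4^{m-1}$ rooted shapes with $m$ vertices. Fix one of the $m$ vertices to be at site $i$, and sum over the sites of the others, starting from the vertices farthest from it. This gives
\[
\sum_{\calT\text{ meeting site }i}2^{|\calT|}P(\calT)\leq\sum_{m\geq1}2^m\,m\,4^{m-1}(2\sqrt\rho)^{m-1}=\frac{2}{(1-16\sqrt\rho)^2}\leq25 .
\]
For each active update outside the last sweep, choose one active update of which it is a child. Follow these choices from each active update that is at a site of $I$ and lies in the last $s$ sweeps. The paths form a family of vertex-disjoint present trees, each meeting $I$. If $N^{(s)}$ is the number of starting updates, then summing over all possible families gives
\[
\E\,2^{N^{(s)}}\leq\prod_{\calT\text{ meeting }I}\{1+2^{|\calT|}P(\calT)\}\leq e^{25|I|}.
\]
Let $s\to\infty$ and use monotone convergence.

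(b) The proposals are independent of $U$, and $U$ determines which of them become coins. This gives the law of the coins. If $x$ and $x'$ differ only at $i$, an update of $i$ moves $x$ to $x'$ with probability $\pi_i(x_i')\prod_{j\neq i}\omega_{ij}(x_i',x_j)$. The product of this probability with $\mu(x)$ is symmetric in $x$ and $x'$. So every update is reversible for $\mu$, and there is a version of the process in which every state has law $\mu$. The value left by an update is determined by its own variables and the values left by its children. By (a), almost surely only finitely many updates are active. So $X$ is the stated function. This function and the law of $U$ do not involve the $\pi_i$, and the argument applies equally to the $\pi_i'$.

(c) A child is at most one sweep earlier than its parent. So all active updates lie in the last $\sum_iN_i$ sweeps, and $\E\sum_iN_i=O(n)$ by (a) and Jensen's inequality. To draw $X$ given $\xi^{(d)}$, generate $U$ backwards until the exploration ends, draw any further coins that are needed, and evaluate.

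To draw $\xi^{(d)}$ given $X$, run the process backwards from $X$. By reversibility, the state before an update is drawn by applying an independent update of the same site to the state after it. Given all the states, the variables of different updates are independent, and each set is conditioned only on producing its own transition. We draw them by rejection sampling. Every possible transition has probability at least $(1-\rho)/(1+e^{2B})$, so $O(1)$ trials suffice on average. We stop when all active updates have been generated, and add fresh coins as needed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-rank1}]
\textit{Small angles.} We may assume that $|u_i|\leq\pi/2$. At most $4R$ coordinates have $|u_i|>\pi/6$. For $x=\pm1$,
\[
e^{\ii u_ix}=c_+e^{\ii\pi x/6}+c_-e^{-\ii\pi x/6},\qquad c_\pm=\frac{\cos u_i}{\sqrt3}\pm\sin u_i,\qquad|c_+|+|c_-|\leq2 .
\]
So we can replace each such $u_i$ by one of $\pm\pi/6$, losing at most a factor $2$ in correlation and not increasing $D(u,0)$. From now on, $|u_i|\leq\pi/6$ for all $i$ and $|\E_\mu[Fe_u]|\geq e^{-4R}$. Put $a_i=\sin^2u_i$ and $g_i(x)=e^{\ii u_ix}/\E_{\pi_i}e^{\ii u_ix}$. The denominator has modulus at least $\cos u_i$. Hence, under $\pi_i$,
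\begin{align}
\label{gi}
\E g_i=1,\qquad\E|g_i-1|^2\leq\tan^2u_i\leq\tfrac43a_i\leq\tfrac13 .
\end{align}

\textit{An imaginary field.} We claim that
\begin{align}
\label{tilt}
\E\Big[F(X)\prod_i\prod_{s\leq N_i}g_i(\xi_{i,s})\Big]\cdot\E_\mu\Big[\prod_ig_i(x_i)\Big]=\E_\mu\Big[F(x)\prod_ig_i(x_i)\Big].
\end{align}
Let $\chi_i$ be $x_i$ standardized to mean $0$ and variance $1$ under $\pi_i$. By (\ref{gi}), $g_i=1+z_i\chi_i$ with $|z_i|<1$. Regard $z\in\C^n$ as a variable. For small real $z$, the functions $\pi_i'=g_i\pi_i$ are positive distributions, and (\ref{tilt}) is Lemma \ref{lem-coins}(b). Conditionally on $U$, the first expectation is a polynomial in $z$. On the unit polydisc it is bounded by $\prod_i2^{N_i}$, which is integrable by Lemma \ref{lem-coins}(a). So both sides of (\ref{tilt}) are analytic on the open polydisc, and the identity extends to it. It follows that the first factor in (\ref{tilt}) equals $\E_\mu[Fe_u]/\E_\mu[e_u]$, whose modulus is at least $e^{-4R}$.

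\textit{Damping the late coins.} Let $M_{i,s}=\prod_{l\leq s}g_i(\xi_{i,l})$, a martingale in $s$ with $M_{i,0}=1$. By (\ref{gi}), $\E|M_{i,s}-M_{i,s-1}|^2\leq(4/3)^sa_i$. For $\lambda\in\C$, define
\[
\psi_{i,N}=1+\sum_{s=1}^N\lambda^s(M_{i,s}-M_{i,s-1}),\qquad\Phi(\lambda)=\E\Big[F(X)\prod_i\psi_{i,N_i}\Big].
\]
The increments are orthogonal, so for fixed $N$,
\begin{align}
\label{psi}
\E|\psi_{i,N}|^2\leq1+a_i\sum_{s=1}^N\big(4|\lambda|^2/3\big)^s .
\end{align}
Let $|\lambda|^2\leq3/2$. Conditioning on $U$, expanding the product and using Lemma \ref{lem-coins}(a), we get
\[
|\Phi(\lambda)|^2\leq\E\prod_i\big(1+2a_i2^{N_i}\big)\leq\prod_i\big(1+2e^{25}a_i\big)\leq\exp(2e^{25}R).
\]
The same bound and dominated convergence show that $\Phi$ is continuous on this closed disc and analytic inside it. The value $\Phi(1)$ is the first factor in (\ref{tilt}), so $|\Phi(1)|\geq e^{-4R}$. By Hadamard's three-circle theorem, $\log\max_{|\lambda|=\varrho}|\Phi(\lambda)|$ is convex in $\log\varrho$. Comparing the radii $1/2$, $1$ and $\sqrt{3/2}$, we find $\lambda$ with $|\lambda|=1/2$ and $|\Phi(\lambda)|\geq e^{-C_1R}$, where $C_1$ is an absolute constant. Fix this $\lambda$.

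\textit{Truncation.} By (\ref{psi}), $\psi_{i,N}$ converges in $L^2$ to a limit $\psi_{i,\infty}$ with $\|\psi_{i,\infty}\|^2\leq1+a_i/2$. Let $\Psi=\prod_i\psi_{i,\infty}$, so that $\|\Psi\|^2\leq e^{R/2}$. Given $U$ and $(\xi_{i,s})_{s\leq N_i}$, the output $X$ is fixed and $\Psi$ has conditional expectation $\prod_i\psi_{i,N_i}$. Therefore $\Phi(\lambda)=\E[F(X)\Psi]$.

The function $\varphi=\prod_i\psi_{i,d}$ equals $\E[\Psi\mid\xi^{(d)}]$. Hence $\|\varphi\|\leq e^{R/4}$ and
\[
\|\Psi-\varphi\|^2=\prod_i\|\psi_{i,\infty}\|^2-\prod_i\|\psi_{i,d}\|^2\leq e^{R/2}\sum_i\frac{a_i3^{-d}}{2}\leq e^R3^{-d}.
\]
For $C_0$ large enough, $\|\Psi-\varphi\|\leq e^{-C_1R}/2$, and so $|\E[F(X)\varphi]|\geq e^{-C_1R}/2\geq e^{-C_0R}\|\varphi\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\textit{One run of Steps 1 and 2.} Every candidate satisfies $\E g^2\leq1$. In Step 2a this holds because $(X,\xi^{(d)})$ has the joint law given by the sampler. Suppose that $|\E_\mu[re_w]|\geq\gamma$ for some $w$. We claim that, with probability at least $0.8$, some candidate has $\E[rg]\geq\alpha$. By Theorem \ref{thm-list}, with probability at least $0.9$ some $v\in\calL$ has $D(v,w)\leq R$. Let $u$ be $w-v$ reduced modulo $\pi$ to $[-\pi/2,\pi/2]^n$.

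In Step 2a, Lemma \ref{lem-coins}(c) provides a noisy oracle for $F_v$, and each coordinate takes $2^d=\poly(1/\gamma)$ values. Lemma \ref{lem-rank1}, applied to $F=re_v$, gives a nonzero rank-one $\varphi$ with $|\E[F_v\varphi]|\geq2\alpha\|\varphi\|$. On the event of Lemma \ref{lem-tt}, its first inequality gives $\|G\|\geq3\alpha/2$. As $r$ is real, its second inequality then gives
\[
\E[rg]=\re\E[F_v\overline G]/\|G\|\geq\|G\|-\alpha/2\geq\alpha .
\]

In Step 2b, note that $|u|^2\leq\pi^2R/4\leq3R$. Let $Z=u\cdot(X-\E X)$ and $P=\sum_{j<\ell}(\ii Z)^j/j!$. By Condition \ref{cond3},
\[
\E|e^{\ii Z}-P|\leq\E Z^\ell/\ell!\leq2^{-\ell}\,\E\cosh(2Z)\leq2^{-\ell}e^{6K^2R}\leq\gamma/2 .
\]
So $|\E[re_vP]|\geq\gamma/2$. The polynomial $P$ is a combination of monomials $x^I$ with $|I|<\ell$, and the moduli of its coefficients sum to at most $e(\pi n)^\ell$. Taking real and imaginary parts proves the claim.

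\textit{The rounds.} Each variable $(Y-h)g$ has second moment at most $4$. By Chebyshev's inequality, the repetitions in Step 3 and a union bound, the following holds with probability at least $0.9$. In every round, all estimates are accurate, and if $\sup_w|\E_\mu[re_w]|>\gamma$, then some candidate from Step 2 has $\E[rg]\geq\alpha$. We work on this event.

A candidate used in an update has $\E[(Y-h)g]\geq3\alpha/4$. Clipping does not increase $|Y-h|$, so the update lowers $\E(Y-h)^2$ by at least $3\alpha^2/4-\alpha^2/4=\alpha^2/2$. This quantity starts at $1$. Hence there are at most $2/\alpha^2$ updates, and the algorithm stops by the rule in Step 3. At that time every candidate has $\E[(Y-h)g]<2\alpha$. A candidate from Step 2 shares no seed with $h$, so $\E[(Y-h)g]=2\E[rg]$ for it. This proves (\ref{resid}). Since $\alpha\leq\gamma$, we also have $|\E[(Y-h)\sign h]|\leq2\gamma$. For $c$ as in the theorem,
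\[
\E[Y\sign h]\geq\E|h|-2\gamma\geq\E[hc]-2\gamma\geq\E[Yc]-2\gamma(1+W).
\]
Therefore $\err(\sign h)\leq\err(c)+\gamma(1+W)\leq\err(c)+\eps$.

\textit{Running time.} With Step 2a, the numbers of rounds, candidates and oracle calls are $\poly(n,1/\gamma)$. Evaluating $h$ takes one conditional draw of the coins for each update. Every point at which $h$ or a candidate is evaluated has marginal law $\mu$, by Lemmas \ref{lem-free} and \ref{lem-coins}(b). So Lemma \ref{lem-coins}(c) bounds the expected cost. With Step 2b, all these numbers are $n^{O(\ell)}$, and $\ell=O(\log(1/\gamma))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-half}]
Every halfspace on $\cube^n$ can be written as $\sign(s)$, where $s(x)=a\cdot x-a_0$ has integer coefficients of size $2^{O(n\log n)}$ \citep{muroga}. Take an integer $M>2\max|s|$ of the same order. On the integers modulo $M$, the sign function is twice the indicator of an interval, minus $1$. Its $j$-th Fourier coefficient is $O(1/(1+|j|))$ for $|j|\leq M/2$. Substituting $s(x)$ in the expansion gives $\|c\|_*=O(\log M)=O(n\log n)$.

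For the second claim, let $m=\lceil\eps^{-2}\rceil$. If $n\leq m$, take $c'=c$. Otherwise, after a small perturbation and a relabeling, assume $|a_1|\geq\dots\geq|a_n|>0$. Let $\sigma^2=\sum_{i>m}a_i^2$, and rescale $s$ so that $\max(|a_m|,\eps\sigma)=1$. The concentration inequality of \citet{esseen} and Lemma \ref{lem-free} give
\[
\P(|s(X)|\leq2)\leq C\int_{-1}^1|\E e^{\ii ts(X)}|\,dt\leq C\int_{-1}^1\exp\Big\{-\frac p4\sum_i\sin^2(ta_i)\Big\}\,dt .
\]
If $\eps\sigma=1$, keep the terms with $i>m$. They have $|ta_i|\leq1$, so the integral is $O(1/\sigma)=O(\eps)$. If $|a_m|=1$, keep the terms with $i\leq m$. For these, $|a_i|\geq1$ and so $\int_{-1}^1\exp\{-pm\sin^2(ta_i)/4\}\,dt=O(m^{-1/2})$. By H\"older's inequality, the integral is again $O(\eps)$.

Write $s=s_0+Z$, where $Z=\sum_{i>m}a_i(x_i-\E X_i)$ and $s_0$ is affine in the first $m$ coordinates. Condition \ref{cond3} and Chebyshev's inequality give $\P(|Z|>m)\leq K^2\eps^2$. Consider the following constraints on an affine function $s_1$, for $y\in\cube^m$:
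\[
\lfloor s_0(y)\rfloor\leq s_1(y)\leq\lfloor s_0(y)\rfloor+1\ \text{ if }|s_0(y)|\leq m+2,\qquad\sign(s_0(y))\,s_1(y)\geq m+2\ \text{ otherwise.}
\]
They are satisfied by $s_0$. Their matrix has entries $\pm1$ and full column rank, so the feasible set has a vertex $s_1$. By Cramer's rule, its coefficients are at most $(m+1)!\,(m+3)$ in modulus. On the event $\{|s|>2,\ |Z|\leq m\}$, the affine function $s_1+Z$ has the sign of $s$, and its modulus lies in $[1,M]$ for some $M=2^{O(m\log m)}$.

Let $q$ be the Fej\'er mean of order $\lceil M/\eps\rceil$ of the square wave of period $4M$ that equals the sign function on $(-2M,2M)$. Then $|q|\leq1$, and $|q(t)-\sign(t)|=O(\eps)$ for $1\leq|t|\leq M$. The moduli of the coefficients of $q$ sum to $O(\log(M/\eps))=O(\eps^{-3})$. So $c'=q(s_1+Z)$ has the required properties.
\end{proof}

\end{document}
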